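\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{{\rm e}}
\newcommand{\I}{{\rm i}}

\begin{document}

\title[Polynomial-time simulation of repulsive lattice bosons]{Permanent Representations and Polynomial-Time Simulation for Repulsive Bosons on a Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical randomized algorithm is given that approximates the canonical and grand-canonical partition functions, the one-particle density matrix and the $N$-particle ground state energy of the Bose--Hubbard model in polynomial time. It applies on every finite graph, at every temperature and filling, for hopping of the unfrustrated sign and any convex on-site interaction. In particular, the ground state problem with negative hopping and repulsion, left open by Childs, Gosset and Webb, is in BPP. The algorithm is a worm algorithm for the currents that arise from the time-sliced permanent representation. Its spectral gap and the mean duration of an update are bounded uniformly in the on-site weights. These bounds also imply that every particle number has inverse-polynomial probability at some fugacity, which gives access to the canonical ensemble. Without convexity, the ground state problem is shown to be NP-hard.
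\end{abstract}

\maketitle

\section{Introduction}

The Bose--Hubbard model \cite{FWGF} is the standard model of interacting bosons on a lattice. If the hopping has the physical sign, its partition function is a sum of positive weights over world lines. The worm algorithm \cite{PST} and its relatives \cite{SS} sample such sums with great practical success. Positivity does not by itself imply efficiency, however. Classical spin glasses have positive weights too, and hard-core bosons with interactions between different sites can simulate all two-local stoquastic Hamiltonians \cite{BrH}.

For the Bose--Hubbard model itself, the complexity has remained undetermined. Childs, Gosset and Webb \cite{CGW} proved that the ground state problem at fixed particle number is QMA-complete for repulsive interaction and the frustrated sign of the hopping. For the physical sign they noted containment in AM \cite{BDOT}, and they asked whether the problem is AM-hard. Tong and Kuwahara \cite{TK} gave a classical algorithm for the partition function which needs high temperature and quasi-polynomial time. Becker, Rouz\'e and Salzmann \cite{BRS} proposed the model as a candidate for quantum advantage and constructed a quantum Gibbs sampler. Their running time bound for the full model is exponential in the number of sites.

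Polynomial bounds are known for related systems. The closest results are that of Bravyi and Gosset \cite{BG} on spin-$\frac12$ XY ferromagnets, which include hard-core bosons with unrestricted particle number, and the mixing bound of Rayudu and Takahashi \cite{RT} for operator loops in such models. More recently, Lee--Yang spin Hamiltonians in a field \cite{Wei}, certain Fermi--Hubbard models \cite{RTPZ} and the classical XY model \cite[Appendix A]{Miao} have been treated. I know of no polynomial bound, classical or quantum, for the soft-core model at general couplings and temperatures.

In this paper I prove such a bound for a classical algorithm, in both ensembles and for all convex on-site interactions.

The time-sliced representation used here is a variant of that of Salmhofer \cite{Sal}. After time slicing, he writes the canonical partition function as an average, over an auxiliary field, of the permanent of a free covariance. A nonnegative kinetic kernel makes that covariance a polynomial in phase factors with nonnegative coefficients. This yields estimates that are uniform in the auxiliary field, and he uses them to control the time-continuum limit. I use a similar time slicing and the same positivity, and prove two estimates in which the on-site factor drops out. The first says that the generating polynomial of the free permanent is Lorentzian, and stays so under every log-concave on-site weight. The second bounds the weight of an open world line. Together they control the worm algorithm. They also give an isoperimetric inequality for the particle number, which is what allows me to fix $N$.

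The passage from a Lorentzian polynomial to a Poincar\'e inequality uses paired variables, states with one defect, and a transport estimate. This method belongs to the recent work on counting common bases of two matroids, by OpenAI \cite{OAI} and by Chen and Liu \cite{CL}, and it goes back in turn to the algorithms for the permanent \cite{JS,JSV}. I claim no originality for it. Because I need a weighted version whose constant does not depend on the weights, a full proof is given in Appendix \ref{appB}. The facts quoted about Lorentzian polynomials are listed in Appendix \ref{appA}.

\section{Lattice Bosons with On-Site Interaction}

\subsection{Kinematics}
Let $X$ be a finite set. I realize the bosonic Fock space on polynomials in variables $(u_x)_{x\in X}$, with orthonormal basis $|n\rangle=\prod_x u_x^{n_x}/\sqrt{n_x!}$. Then $a_x^\dagger$ is multiplication by $u_x$, and $a_x=\partial/\partial u_x$. The second quantization $\Gamma(C)$ of a matrix $C$ is the substitution $u_x\mapsto\sum_yC_{yx}u_y$. The trace over the $N$-particle space is denoted by $\Tr_N$.

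Every site has an occupation cutoff $M_x\ge1$. Set
\[
M=\max_xM_x,\qquad N_*=\sum_xM_x .
\]
Let $\cH$ be the span of the $|n\rangle$ with $n_x\le M_x$ for all $x$, and $P$ the orthogonal projection onto $\cH$. Then $\dim\cH\le2^{N_*}$. If all $M_x\ge N$, the cutoff has no effect on the $N$-particle space.

\subsection{Hamiltonians}
Let $t$ be a symmetric matrix with $t_{xy}\ge0$ and $t_{xx}=0$. Let $w_x:\{0,\dots,M_x\}\to\mathbb R$ satisfy $w_x(0)=0$. On $\cH$, set
\begin{equation}\label{H}
H=-PAP+V,\qquad A=\sum_{x,y}t_{xy}\,a_x^\dagger a_y,\qquad V=\sum_xw_x(n_x).
\end{equation}
Except in Section \ref{attr}, every $w_x$ is assumed to be convex. The Bose--Hubbard model is the case
\begin{equation}\label{BH}
w_x(n)=\tfrac12U_x\,n(n-1)+v_xn,\qquad U_x\ge0 .
\end{equation}
Traps, disorder, long-range hopping, hard cores and on-site three-body repulsion are all allowed. Let $J$ be a common upper bound for all $\sum_yt_{xy}$ and all $|w_x(n)|$, and set $B=JN_*$. Then $\|H\|\le2B$.

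\subsection{Ensembles}
For $\beta>0$ and $0\le N\le N_*$, let $Z_N$ be the trace of $\E^{-\beta H}$ over the $N$-particle subspace of $\cH$. Let $\rho_N$ be the corresponding Gibbs state and $\lambda_N$ the lowest eigenvalue of $H$ on that subspace. The grand-canonical partition function is $\sum_N\E^{\beta\mu N}Z_N$.

\section{Main Results}

The data $t,w,\beta,\delta$ are rational numbers. All running times may also depend polynomially on their encoding length.

\begin{theorem}\label{main}
Let the $w_x$ be convex, $0\le N\le N_*$ and $0<\delta<1$. There are classical randomized algorithms, with running time polynomial in $N_*$, $\beta J$ and $1/\delta$, which
\begin{enumerate}
\item[(a)] compute $\log Z_N$ with error at most $\delta$;
\item[(b)] produce occupation numbers $n$ whose law is within total variation distance $\delta$ of $\langle n|\rho_N|n\rangle$;
\item[(c)] compute $\Tr(\rho_N\,a_x^\dagger a_y)$ with error at most $\delta$.
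\end{enumerate}
Moreover,
\begin{enumerate}
\item[(d)] $\lambda_N$ can be computed with error at most $\delta$ in time polynomial in $N_*$, $J$ and $1/\delta$.
\end{enumerate}
In {\rm(a)}, {\rm(c)} and {\rm(d)} the success probability is at least $3/4$.
\end{theorem}

The Hamiltonian of \cite{CGW} on a graph with adjacency matrix $G$ is
\[
t_{\rm hop}\sum_{x,y}G_{xy}a_x^\dagger a_y+J_{\rm int}\sum_xn_x(n_x-1).
\]
For $t_{\rm hop}<0$ and $J_{\rm int}\ge0$ it has the form \eqref{H}, \eqref{BH}, with $M_x=N$ and with self-loops absorbed in $v_x$. By (d), its ground state problem, with $N$ and the inverse precision in unary, is in promise BPP. So it is not AM-hard unless ${\rm AM}={\rm BPP}$.

Theorem \ref{main} is proven in Section \ref{can}. Section \ref{gc} extends (a) to the grand-canonical model without cutoff. The underlying statement concerns the worm algorithm on a space-time graph with $\ell$ time slices. This graph has edge set $E$, with $|E|\le\ell|X|^2$.

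\begin{theorem}\label{worm}
Let the $w_x$ be convex and let $\ell$ satisfy \eqref{small} below. For every fugacity $z>0$, the worm update of Section \ref{update} is reversible with respect to the time-sliced grand-canonical measure $\pi$, and its spectral gap is at least
\[
\frac1{8M^3|E|^2}.
\]
An update started from $\pi$ consists, on average, of at most $1+2N_*|E|$ local moves.
\end{theorem}

The couplings and the temperature enter these bounds only through the number of slices. Theorem \ref{worm} is proven in Section \ref{an2}, using the estimates of Section \ref{an1}.

\begin{theorem}\label{hard}
For $M_x=3$ and the attractive interaction $w_x(n)=\frac12n(3-n)$, computing $\lambda_N$ with inverse-polynomial error is NP-hard.
\end{theorem}

Thus convexity cannot be dropped from Theorem \ref{main} unless ${\rm NP}\subseteq{\rm BPP}$. The proof is in Section \ref{attr}.

\section{Permanent Formulas}

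\subsection{Time slicing}
Let $\eps=\beta/\ell$, and assume throughout that
\begin{equation}\label{small}
\ell\ge6,\qquad\eps B\le c_0,
\end{equation}
where $c_0\le1/6$ is a sufficiently small absolute constant. Set
\[
K=1+\eps t,\qquad
\omega_x(n)=\begin{cases}1-\eps w_x(n),&n\le M_x,\\0,&n>M_x,\end{cases}
\qquad\Omega=\prod_x\omega_x(n_x).
\]
The matrix $K$ is positive definite and has nonnegative entries. The function $\omega_x$ is positive and concave on $\{0,\dots,M_x\}$, so it is log-concave:
\begin{equation}\label{lc}
\omega_x(n)\,\omega_x(n+2)\le\omega_x(n+1)^2\qquad(n\ge0).
\end{equation}
Define $Z_N^{(\ell)}=\Tr_N(\Gamma(K)\Omega)^\ell$.

\begin{lemma}\label{trotter}
On $\cH$, $\Omega^{1/2}\Gamma(K)\Omega^{1/2}=\E^{-\eps H'}$. Here $H'$ is self-adjoint, conserves particle number, and satisfies $\|H'-H\|\le C\eps B^2\le B$ with an absolute constant $C$. In particular,
\[
|\log Z_N^{(\ell)}-\log Z_N|\le C\beta^2B^2/\ell .
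\]
\end{lemma}

\begin{proof}
On $N\le N_*$ particles, $\Gamma(K)=(1+\eps t)^{\otimes N}=1+\eps A+O(\eps^2B^2)$ in operator norm. On $\cH$, $\Omega^{1/2}=1-\frac\eps2V+O(\eps^2B^2)$. The product is therefore self-adjoint and equal to $1-\eps H+O(\eps^2B^2)$. Expanding its logarithm gives the bound on $H'-H$. The last assertion follows from the min-max principle, because $Z_N^{(\ell)}$ is the canonical partition function of $H'$.
\end{proof}

\subsection{Auxiliary fields}
Let $S=\mathbb Z_\ell\times X$, and introduce a field $h:S\to\mathbb R$. Let $\langle\cdot\rangle_h$ be the linear functional on polynomials in the phases $\E^{\I h_{j,x}}$ which is given by
\[
\Big\langle\prod_{j,x}\E^{\I n_{j,x}h_{j,x}}\Big\rangle_h=\prod_{j,x}\omega_x(n_{j,x}).
\]
Then $\Omega=\langle\Gamma(\E^{\I h_j})\rangle_h$. Since $\Gamma$ is multiplicative,
\begin{equation}\label{perm}
Z_N^{(\ell)}=\langle\Tr_N\Gamma(C(h))\rangle_h
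=\frac1{N!}\sum_{x_1,\dots,x_N}\Big\langle\operatorname{Perm}\big(C(h)_{x_r,x_s}\big)_{r,s=1}^N\Big\rangle_h,
\end{equation}
with the covariance $C(h)=K\E^{\I h_{\ell-1}}\cdots K\E^{\I h_0}$. For the weights $\omega_x(n)=\E^{-\eps Un^2/2}$ the functional is a Gaussian average, and \eqref{perm} is the permanent formula of \cite{Sal}.

The entries of $C(h)$ are polynomials in the phases with nonnegative coefficients. This is the reason for Salmhofer's bound $|C(h)_{xy}|\le C(0)_{xy}$. It does not make direct sampling of $h$ efficient, because the average in \eqref{perm} can be exponentially smaller than the bound. I therefore use the positivity of the coefficients and average term by term.

\section{The Current Representation}

\subsection{Currents}
Draw a directed edge $e$ from $(j,x)$ to $(j+1,y)$ whenever $K_{xy}>0$, and set $K_e=K_{xy}$. This defines $E$. For $v=(j,x)$, set $\omega_v(n)=z^{n/\ell}\omega_x(n)$. These weights again satisfy \eqref{lc}.

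A \emph{state} assigns two numbers $k_e,k_e'\in\{0,\dots,M\}$ to every edge. They count the particles that depart along $e$ and the particles that arrive along $e$. The weight of a state is $W=\prod_{v\in S}W_v$, where
\begin{equation}\label{Wv}
W_v=n_v!\;\omega_v(n_v)\prod_{e\text{ out of }v}\frac{K_e^{k_e}}{k_e!}
\qquad\text{if}\quad
\sum_{e\text{ into }v}k_e'=\sum_{e\text{ out of }v}k_e=:n_v,
\end{equation}
and $W_v=0$ if the two sums differ. A state is called
\begin{itemize}
\item \emph{closed} if $k'=k$;
\item a \emph{worm of type} $(e,f)$, where $e\ne f$, if $k'=k-1_e+1_f$;
\item a \emph{stub at} $e$ if $k'=k-1_e$.
\end{itemize}
Here $1_e$ is a unit vector. Let $\cZ$ be the total weight of the closed states, and $\pi=W/\cZ$ the resulting probability measure on them. Let $\cZ_{ef}$ be the total weight of the worms of type $(e,f)$.

\begin{lemma}\label{currents}
A closed state of positive weight has the same number $N$ of particles in every slice. The states with a given $N$ have total weight $Y_N=z^NZ_N^{(\ell)}$. Conditionally on $N$, the occupation numbers in slice $0$ have the law $\langle n|\E^{-\beta H'}|n\rangle/Z_N^{(\ell)}$.
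\end{lemma}

\begin{proof}
By the multinomial theorem,
\begin{equation}\label{multi}
\Gamma(K)\prod_xu_x^{n_x}=\sum_{k:\ \sum_yk_{xy}=n_x}\ \prod_xn_x!\ \prod_{x,y}\frac{(K_{xy}u_y)^{k_{xy}}}{k_{xy}!}.
\end{equation}
Evaluate the trace in \eqref{perm} in the monomial basis, insert \eqref{multi} in every slice, and apply $\langle\cdot\rangle_h$. This gives \eqref{Wv}. The diagonal entries of $(\Gamma(K)\Omega)^\ell$ on $\cH$ are unchanged by conjugation with diagonal matrices, so they equal those of $\E^{-\beta H'}$.
\end{proof}

\subsection{The worm update}\label{update}
Every edge has two \emph{ends}: $e^+$ at its source and $e^-$ at its target. It is convenient to describe a state by the vector $m=(m_\alpha)$, indexed by the ends, with
\[
m_{e^-}=k_e',\qquad m_{e^+}=M-k_e .
\]
Set $W(m)=0$ if some $m_\alpha\notin\{0,\dots,M\}$. An update from a closed state $m$ proceeds as follows.
\begin{enumerate}
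\item Choose one of the $2|E|$ ends uniformly. Call it $\alpha$, and call its edge $e$. If $m_\alpha=0$, stop. Otherwise pass to the stub $\sigma=m-1_\alpha$.
\item Choose an end $\alpha'$ with probability proportional to $W(\sigma+1_{\alpha'})$, and pass to $\sigma+1_{\alpha'}$. If $\alpha'$ belongs to $e$, this state is closed; stop.
\item Otherwise the state is a worm of type $(e,f)$, where $f$ is the edge of $\alpha'$. Lower one of the two ends of $f$ by one, chosen uniformly. Call the resulting stub $\sigma$, and go to (2).
\end{enumerate}
In (3) both ends of $f$ can be lowered, because their values add up to $M+1$. In (2), particle conservation fails at exactly one vertex, the head of the worm, and only ends at that vertex can be chosen. I call an execution of (2) a \emph{local move}. The update is a discrete-time, heat-bath form of the worm and directed-loop updates \cite{PST,SS}.

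These steps are those of a random walk on an electrical network. A closed state $m$ of positive weight is linked to all the stubs $m-1_\alpha$, with a loop in place of the link if $m_\alpha=0$. A worm $m$ of type $(e,f)$ and positive weight is linked to the two stubs $m-1_{f^\pm}$. Each of these links and loops has conductance $W(m)$. For a function $g$ on the nodes, set
\[
D(g)=\sum_{\text{links }(m,\sigma)}W(m)\,\big(g(m)-g(\sigma)\big)^2 .
\]

\section{Analysis 1: Uniform Bounds}\label{an1}

\subsection{The signature of the vertex weights}
See Appendix \ref{appA} for the definition of a Lorentzian polynomial. Write $\xi^m/m!=\prod_\alpha\xi_\alpha^{m_\alpha}/m_\alpha!$.

\begin{lemma}\label{lor}
The polynomial $F=\sum_mW(m)\,\xi^m/m!$, where the sum runs over all states, is Lorentzian of degree $M|E|$.
\end{lemma}

\begin{proof}
Every end lies at one vertex, so $F=\prod_vF_v$, with $F_v$ formed from $W_v$ and the ends at $v$. By (L2) it suffices to treat $F_v$. Write $\omega=\omega_v$.

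Let $b$ be the out-degree of $v$. The support of $F_v$ consists of the $m$ with entries in $\{0,\dots,M\}$ and total $Mb$ whose sum over the incoming ends lies in the support of $\omega$, which is an interval. To check the exchange property, let $m,\tilde m$ be in the support with $m_\alpha>\tilde m_\alpha$. Choose $\alpha'$ with $m_{\alpha'}<\tilde m_{\alpha'}$, of the same kind (incoming or outgoing) as $\alpha$ if possible. Then $m-1_\alpha+1_{\alpha'}$ has the same incoming sum as $m$, or its incoming sum is one step closer to that of $\tilde m$. So it is in the support.

Now let $m$ have total $Mb-2$. We may assume that all $m_\alpha\le M$, since otherwise $\partial^mF_v=0$. Let $n$ be the incoming sum. Then $\sum_{e\text{ out of }v}k_e=n+2$. The Hessian of $\partial^mF_v$ has the entries $W_v(m+1_\alpha+1_{\alpha'})$. Put
\[
\eta_e=\frac{\xi_{e^+}}{K_e},\qquad p=\sum_{e\text{ into }v}\xi_{e^-},\qquad q=\sum_{e\text{ out of }v}k_e\eta_e .
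\]
By \eqref{Wv}, the quadratic form of the Hessian is $n!\prod_e(K_e^{k_e}/k_e!)$ times
\[
(n+2)(n+1)\,\omega(n+2)\,p^2+2(n+1)\,\omega(n+1)\,pq+\omega(n)\Big(q^2-\sum_ek_e\eta_e^2\Big).
\]
The Schwarz inequality gives $\sum_ek_e\eta_e^2\ge q^2/(n+2)$. So this expression is at most
\[
(n+1)\Big[(n+2)\,\omega(n+2)\,p^2+2\,\omega(n+1)\,pq+\frac{\omega(n)}{n+2}\,q^2\Big].
\]
The binary form in brackets has determinant $\omega(n)\omega(n+2)-\omega(n+1)^2\le0$. Hence the Hessian is not positive definite on any two-dimensional subspace.
\end{proof}

For $\omega(n)=z^{n/\ell}$ the determinant vanishes. The Bose factor $n!$ is thus exactly compensated in the free gas, and convexity of $w_x$ gives the required sign.

\subsection{The weight of an open worm}
Let $f$ leave slice $j'$ and $e$ leave slice $j$, and let $r\in\{0,\dots,\ell-1\}$ be $j-j'$ modulo $\ell$. A worm of type $(e,f)$ and positive weight has $N+1$ particles in the $r$ slices $j'+1,\dots,j'+r$ and $N$ particles in the others, for some $N\ge0$. Let $\cZ_{ef}(N)$ be the total weight of these worms. The next bound plays the role that the estimate on nearly perfect matchings has in \cite{BG}.

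\begin{lemma}\label{open}
$\cZ_{ef}(N)\le2N_*\,Y_N^{1-r/\ell}\,Y_{N+1}^{r/\ell}$, where the last factor is $1$ for $r=0$. Consequently $\cZ_{ef}\le2N_*\cZ$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the sites of the targets of $e$ and $f$. Write $\Gamma=\Gamma(K)$, and include the fugacity factor in $\Omega$. All matrices that follow have nonnegative entries in the monomial basis.

Compare the weights with \eqref{multi}. The time step containing $f$ is bounded entrywise by $a_y^\dagger\Gamma$. The step containing $e$ is bounded by $a_x\Gamma$, because only terms with $k_e\ge1$ occur, and $a_x$ multiplies these by an integer $\ge k_e$. For $r=0$ the common step is bounded by $a_y^\dagger a_x\Gamma$. Let
\[
T=\Gamma^{1/2}\Omega\Gamma^{1/2}\ge0,\qquad
\tilde a=\Gamma^{-1/2}a_x\Gamma^{1/2},\qquad
\tilde b=\Gamma^{-1/2}a_y^\dagger\Gamma^{1/2}.
\]
Then $\Tr_NT^\ell=Y_N$, and by cyclicity of the trace,
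\[
\cZ_{ef}(N)\le\Tr_N\big(T^{\ell-r}\,\tilde a\,T^r\,\tilde b\big)\quad(r\ge1),\qquad
\cZ_{ef}(N)\le\Tr_N\big(T^\ell\,\tilde b\,\tilde a\big)\quad(r=0).
\]
Only sectors with at most $N_*$ particles contribute. There $\|\Gamma^{\pm1/2}\|\le\E^{\eps B}$, so $\|\tilde a\|\,\|\tilde b\|\le\E^{4\eps B}N_*\le2N_*$. H\"older's inequality for Schatten norms, with exponents $\ell/(\ell-r)$ and $\ell/r$, gives the first claim. The second follows by summing $Y_N^{1-\theta}Y_{N+1}^\theta\le(1-\theta)Y_N+\theta Y_{N+1}$ over $N$.
\end{proof}

\section{Analysis 2: Relaxation}\label{an2}

\begin{lemma}\label{poinc}
For every function $g$ on the nodes of the network,
\[
\cZ\,\Var_\pi(g)\le4M^3|E|\,D(g).
\]
\end{lemma}

\begin{proof}
Outline. --- Polarization replaces every edge by $M$ pairs of binary variables. Lemma \ref{paired} of Appendix \ref{appB} applies to the polarized polynomial. Summing over the binary variables costs a factor $2M^2$.

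Details. --- Replace each variable $\xi_\alpha$ of $F$ by $M$ variables $\xi_{\alpha,1},\dots,\xi_{\alpha,M}$ as in (L3), and multiply by $(M!)^{|E|}$. By Lemma \ref{lor} the result $\hat F$ is Lorentzian and multi-affine. If a set $\mathsf B$ of variables contains $m_\alpha$ copies of $\xi_\alpha$ for each $\alpha$, its coefficient is
\[
\hat F(\mathsf B)=W(m)\prod_e\frac{(M-m_{e^-})!\,(M-m_{e^+})!}{M!}.
\]
Group the variables into the $d=M|E|$ pairs $\{\xi_{e^-,s},\xi_{e^+,s}\}$.

Fix an edge and write $p=m_{e^-}$, $q=m_{e^+}$. Suppose that $\mathsf B$ misses $a$ of the $M$ pairs of this edge and contains $b$ of them, where $a,b\in\{0,1\}$. Then $p+q=M-a+b$, and there are $M!/((p-b)!\,(q-b)!)$ arrangements. After summation over them, the factor of this edge becomes
\begin{equation}\label{lump}
1\quad\text{if }a=0,\qquad\qquad(p-b+1)(q-b+1)\le M^2\quad\text{if }a=1 .
\end{equation}

Apply Lemma \ref{paired} to $\hat F$ and the function $\mathsf B\mapsto g(m(\mathsf B))$, extended by zero where $m(\mathsf B)$ is not a node. By \eqref{lump}, the transversals lying over a closed state $m$ have total weight $W(m)$. So the left hand side of that lemma is $\cZ\Var_\pi(g)$.

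Every nonzero term on the right hand side lies over a link $(m,m-1_\alpha)$. If $m$ is a worm, these terms have total coefficient at most $M^2W(m)$, by \eqref{lump}. If $m$ is closed, there are two contributions. Transversals give at most $MW(m)$, because there are $m_\alpha\le M$ variables that can be removed. Sets that miss one pair and contain another pair, both on the edge of $\alpha$, give at most $M^2W(m)$. Hence $\sum_iD_i\le2M^2D(g)$, and the claim follows from $2d-1\le2M|E|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{worm}]
The random walk on the network is reversible with respect to the total conductance at a node. This equals $2|E|W(m)$ at a closed state. The update $Q$ is this walk, observed at its visits to closed states. So $Q$ is reversible with respect to $\pi$.

Given $g$ on the closed states, let $\hat g$ be its harmonic extension to the other nodes, with $\hat g=0$ on components that contain no closed state. Summation by parts and Lemma \ref{poinc} give
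\[
\langle g,(1-Q)g\rangle_\pi=\frac{D(\hat g)}{2|E|\cZ}\ge\frac{\Var_\pi(g)}{8M^3|E|^2}.
\]

The number of local moves equals the number of visits to stubs. By Kac's formula, its mean is at most the total conductance at the stubs divided by $2|E|\cZ$. By Lemma \ref{open}, this is at most
\[
\frac{2|E|\cZ+2\sum_{e\ne f}\cZ_{ef}}{2|E|\cZ}\le1+2N_*|E| .\qedhere
\]
\end{proof}

\section{The Canonical Ensemble}\label{can}

\subsection{Distribution of the particle number}
Let $p(N)=Y_N/\cZ$. A grand-canonical sampler is of no use for a value of $N$ that is exponentially unlikely at every fugacity, as happens at phase coexistence. The next lemma excludes this.

\begin{lemma}\label{iso}
Let $\Lambda=16M^3|E|^3N_*$. For every $z>0$ and $1\le N\le N_*$,
\[
\Big(\sum_{N'<N}p(N')\Big)\Big(\sum_{N'\ge N}p(N')\Big)\le\Lambda\,\big(p(N-1)\,p(N)\big)^{1/3}.
\]
\end{lemma}

\begin{proof}
For any node let $\nu=\ell^{-1}\sum_ek'_e$, and let $g$ be the indicator function of $\{\nu>N-\frac12\}$. On closed states $\nu$ is the particle number, so $\Var_\pi(g)$ is the left hand side. On a worm counted by $\cZ_{ef}(N')$, $\nu=N'+r/\ell$.

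Along a link, $\nu$ changes by at most $1/\ell\le1/6$. A link $(m,\sigma)$ therefore contributes to $D(g)$ only if $m$ is a worm with $N'=N-1$ and $\frac13\le r/\ell\le\frac23$. Every worm has two links, and $p\le1$. Thus Lemma \ref{open} gives
\[
D(g)\le4|E|^2N_*\,\cZ\,\big(p(N-1)\,p(N)\big)^{1/3}.
\]
Now apply Lemma \ref{poinc}.
\end{proof}

\subsection{Equilibration}
For $j\in\mathbb Z$ let $z_j=(1+1/(\ell N_*))^{\ell j}$, so that $z_j^{1/\ell}$ is rational. Denote the corresponding measures by $\pi_j$ and $p_j$. Since $\sum_vn_v\le\ell N_*$,
\begin{equation}\label{warm}
\E^{-1}\pi_j\le\pi_{j-1}\le\E\,\pi_j .
\end{equation}
By Lemma \ref{trotter}, $Z_N^{(\ell)}\ge\E^{-3\beta B}$ for $N\le N_*$, and $\sum_NZ_N^{(\ell)}\le2^{N_*}\E^{3\beta B}$. For $0<\eta<\frac14$ set
\[
j_*=\big\lceil N_*\big(N_*+9\beta B+\log_2(1/\eta)\big)\big\rceil .
\]
Then $z_{j_*}\ge2^{j_*/N_*}\ge\eta^{-1}2^{N_*}\E^{6\beta B}$, and hence
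\begin{equation}\label{ends}
p_{-j_*}(0)\ge1-\eta,\qquad p_{j_*}(N_*)\ge1-\eta .
\end{equation}

\begin{lemma}\label{sample}
For $|j|\le j_*$, the measure $\pi_j$ can be sampled with total variation error at most $(4j_*+1)\eta$, in time polynomial in $N_*$, $\ell$ and $1/\eta$.
\end{lemma}

\begin{proof}
Start from the empty state. By \eqref{ends} its law is within $\eta$ of $\pi_{-j_*}$. For $i=-j_*+1,\dots,j$ in turn, perform $R$ steps of the lazy chain $\frac12(1+Q)$ at fugacity $z_i$.

Suppose first that stage $i$ starts exactly from $\pi_{i-1}$. By \eqref{warm} and Theorem \ref{worm}, a suitable $R=O(M^3|E|^2\log(1/\eta))$ brings the law within $\eta$ of $\pi_i$. During the stage the law stays below $\E\,\pi_i$. So the expected number of local moves is at most $\E R(1+2N_*|E|)$. Abort the stage if it uses more than $1/\eta$ times this number. By Markov's inequality this has probability at most $\eta$.

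Total variation errors add over the at most $2j_*$ stages. By \eqref{small}, $j_*$ is polynomially bounded. Every local move is a choice among polynomially many alternatives with rational probabilities of polynomial length.
\end{proof}

Such choices can be made with fair bits up to an exponentially small error, which I absorb in $\eta$.

\subsection{Proof of Theorem \ref{main}}
(a) Choose $\ell=O(1+\beta^2B^2/\delta)$ so that \eqref{small} holds and the error in Lemma \ref{trotter} is at most $\delta/2$.

Fix $1\le N'\le N_*$. By \eqref{ends} there is a first $j\in(-j_*,j_*]$ at which the event of at least $N'$ particles has $\pi_j$-probability at least $\frac14$. By \eqref{warm}, that probability is at most $\E/4<\frac34$. Lemma \ref{iso} then gives
\[
p_j(N'-1)\ge q_0,\qquad p_j(N')\ge q_0,\qquad\text{where }q_0=\Big(\frac3{16\Lambda}\Big)^3 .
\]

Put $\theta=q_0\delta/(100N_*)$, and choose an inverse-polynomial $\eta$ with $(4j_*+1)\eta\le\theta/2$. Draw independent samples by Lemma \ref{sample} for every $|j|\le j_*$. By Hoeffding's inequality, polynomially many samples suffice to make all empirical frequencies $\hat p_j(N')$ accurate to within $\theta$, with probability at least $1-\delta/4$.

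For each $N'$ select a $j$ at which both $\hat p_j(N'-1)$ and $\hat p_j(N')$ are at least $q_0/2$. We have just seen that one exists. The true probabilities are then at least $q_0/4$, so both frequencies have relative error at most $\delta/(25N_*)$. By Lemma \ref{currents},
\[
\frac{Z_{N'}^{(\ell)}}{Z_{N'-1}^{(\ell)}}=\frac{p_j(N')}{z_j\,p_j(N'-1)} .
\]
The logarithm of this ratio is thus known to within $\delta/(2N_*)$. Since $Z_0^{(\ell)}=1$, summation over $N'\le N$ proves (a). The success probability can be increased in the usual way, by taking medians.

(b) The case $N=0$ is trivial. Otherwise use the $j$ selected for $N$. Draw samples until one has $N$ particles, and return its occupation numbers in slice $0$. Because $p_j(N)\ge q_0/4$, the number of attempts can be limited to $O(q_0^{-1}\log(2/\delta))$, and conditioning increases the sampling error by a factor $O(1/q_0)$.

By Lemma \ref{currents}, the target law is the diagonal of the canonical Gibbs state of $H'$. Its relative entropy with respect to $\rho_N$ is at most $2\beta\|H'-H\|\le2C\beta^2B^2/\ell$. By Pinsker's inequality, $\ell=O(1+\beta^2B^2/\delta^2)$ makes the trace distance at most $\delta/4$.

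(c) For $x=y$ use (b) and take an empirical mean. For $x\ne y$, let $\phi(s)$ be $\log Z_N$ with $t_{xy}=t_{yx}$ increased by $s\ge0$. Then
\[
\phi'(0)=2\beta\Tr(\rho_Na_x^\dagger a_y),\qquad0\le\phi''\le4\beta^2M^2 .
\]
So $(\phi(s)-\phi(0))/(2\beta s)$ differs from the required value by at most $\beta sM^2$. Take $\beta s=\delta/(2M^2)$, and compute $\phi(0)$ and $\phi(s)$ by (a) with error $\delta^2/(4M^2)$.

(d) Since $\dim\cH\le2^{N_*}$,
\[
\lambda_N-N_*/\beta\le-\beta^{-1}\log Z_N\le\lambda_N .
\]
Apply (a) with $\beta=2N_*/\delta$. \qed

\section{Remarks about the Grand-Canonical Ensemble}\label{gc}

With cutoffs, the grand-canonical partition function is a sum of $N_*+1$ positive terms, each of which is computed by Theorem \ref{main}(a).

Now consider the model \eqref{BH} without cutoffs, with $U_x\ge U>0$. Let $J'$ be an upper bound for all $U_x$ and all $|v_x-\mu|+\sum_yt_{xy}$. On the $N$-particle space, whose dimension is at most $2^{N+|X|}$,
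\[
H-\mu N\ge\frac{UN^2}{2|X|}-\Big(J'+\frac U2\Big)N .
\]
It follows that $\E^{\beta\mu N}Z_N\le2^{|X|-N}$ as soon as $N\ge|X|\,(1+2J'/U+3/(\beta U))$. Let $N_1$ be the least integer that exceeds both this threshold and $|X|+\log_2(2/\delta)$. The terms with $N>N_1$ add up to at most $\delta/2$, while the term $N=0$ equals $1$. The terms with $N\le N_1$ are unchanged by the cutoff $M_x=N_1$.

So the logarithm of the grand-canonical partition function on the full Fock space can be computed with error $\delta$ in time polynomial in $|X|$, $\beta J'$, $1/(\beta U)$ and $1/\delta$. This is the free energy problem of \cite{TK,BRS}, for hopping of the physical sign.

\section{The Effect of an Attraction}\label{attr}

\begin{proof}[Proof of Theorem \ref{hard}]
Take a graph on $X$ with $b\ge1$ edges, and let $t$ be $\tau$ times its adjacency matrix. Write $H=V-\tau A_1$. Then $\|A_1\|\le a:=6b$. Choose $\tau=1/(12a^3)$.

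The kernel of $V$ is spanned by the $|n\rangle$ with $n\in\{0,3\}^X$. Let $\Pi$ be the projection onto it. Then $\Pi A_1\Pi=0$, and $V\ge1$ on the orthogonal complement. The lowest eigenvalue $\lambda=\min_N\lambda_N$ lies in $[-\tau a,0]$. Taking the Schur complement gives
\[
\lambda=-\tau^2\big\|\Pi A_1\big(\Pi^\perp(H-\lambda)\Pi^\perp\big)^{-1}A_1\Pi\big\| .
\]
The inverse differs from $V^{-1}$ on the complement by at most $3\tau a$ in norm. Hence
\[
\Big|\lambda+\tau^2\|\Pi A_1V^{-1}A_1\Pi\|\Big|\le3\tau^3a^3=\tau^2/4 .
\]

From $n\in\{0,3\}^X$, a particle can hop only from a full site to an empty neighbour. The amplitude is $\sqrt3$ and the resulting energy is $V=2$. The resulting state determines both $n$ and the edge. So $\Pi A_1V^{-1}A_1\Pi$ is diagonal, and its entry at $n$ is $\frac32$ times the number of edges between full and empty sites. Knowing all $\lambda_N$ to within $\tau^2/4$ therefore determines the size of a maximum cut, which is NP-hard \cite{GJS}.
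\end{proof}

\section{Conclusion and Outlook}

For unfrustrated hopping and convex on-site interaction, the equilibrium quantities of Theorem \ref{main} can be computed classically in polynomial time, so they admit no superpolynomial quantum speedup. The proof uses no information about the phase of the system. It applies equally to superfluid, Mott and disordered regimes, and at the transitions between them.

The two hypotheses have separate roles. Nonnegativity of the hopping gives the positive expansion of the permanent, as in \cite{Sal}. Convexity enters the estimates only through the sign of one $2\times2$ determinant, in Lemma \ref{lor}. Neither hypothesis can simply be omitted, by \cite{CGW} and Theorem \ref{hard}.

The polynomials obtained here have high degree, and they do not explain the speed observed in practice. I have analyzed a discrete-time worm update; the continuous-time version of \cite{PST} is not covered. The attractive model without an occupation cutoff, which is also raised in \cite{CGW}, remains open.

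\appendix

\section{Lorentzian Polynomials}\label{appA}

A homogeneous polynomial $F$ of degree $d$ with nonnegative coefficients is \emph{Lorentzian} if the following two conditions hold \cite[Theorem 2.25]{BH}.
\begin{itemize}
\item Its support has the exchange property. That is, for $m,\tilde m$ in the support and $m_\alpha>\tilde m_\alpha$, there is $\alpha'$ with $m_{\alpha'}<\tilde m_{\alpha'}$ such that $m-1_\alpha+1_{\alpha'}$ is in the support.
\item The Hessian of every partial derivative of order $d-2$ has at most one positive eigenvalue.
\end{itemize}
Br\"and\'en and Huh \cite{BH} prove that the following operations preserve this class, to which the zero polynomial is added.
\begin{enumerate}
\item[(L1)] Linear substitutions with nonnegative coefficients, and derivatives in nonnegative directions (Theorem 2.10, Corollary 2.11).
\item[(L2)] Products (Corollary 2.32).
\item[(L3)] Polarization (Proposition 3.1). If $F$ has degree at most $M$ in each variable, this replaces $\xi_\alpha^m$ by $\binom Mm^{-1}$ times the $m$th elementary symmetric polynomial in $\xi_{\alpha,1},\dots,\xi_{\alpha,M}$.
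\item[(L4)] Taking the multi-affine part (Corollary 3.5).
\end{enumerate}

\section{A Poincar\'e Inequality for Paired Variables}\label{appB}

As explained in the introduction, the method of this appendix is that of \cite{OAI,CL}.

For a multi-affine polynomial $F$, let $F(\mathsf B)$ be the coefficient of the monomial with variable set $\mathsf B$. Write $T+a$ for $T\cup\{a\}$. A \emph{transversal} of a family of disjoint pairs is a set consisting of one element from each pair. To \emph{contract} a pair $\{p,q\}$ means to apply $\partial_p+\partial_q$ and then set both variables to zero. By (L1), this preserves the Lorentzian property. Call $F$ \emph{positive} if all multi-affine monomials of its degree have positive coefficients.

\begin{lemma}\label{transport}
Let $F$ be positive, multi-affine and Lorentzian of degree $n+1$. Let its variables form a set $R$ and $n$ pairs $P_1,\dots,P_n$. For $u\in\mathbb R^R$ and a transversal $T$ of the pairs, set $F_u(T)=\sum_{r\in R}u_rF(T+r)$. Set
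\[
Q_k(u)=-\sum_{r\ne r'}u_ru_{r'}\sum_{T'}F(T'+r+r'),
\]
where $(r,r')$ runs over ordered pairs in $R$, and $T'$ over the transversals of the pairs other than $P_k$. If $\sum_TF_u(T)=0$, then for every function $g$,
\begin{equation}\label{tr}
2\sum_TF_u(T)g(T)\le\sum_{k=1}^nQ_k(u)+\frac12\sum_{\{T,\tilde T\}}F(T\cup\tilde T)\big(g(T)-g(\tilde T)\big)^2 .
\end{equation}
The last sum runs over unordered pairs of transversals that differ in exactly one $P_k$.
\end{lemma}

\begin{proof}
The proof is by induction on $n$. For $n=0$ both sides vanish. Let $P_n=\{p,q\}$, and let $T'$ run over the transversals of $P_1,\dots,P_{n-1}$. Put
\[
I=\sum_{T'}F_u(T'+p)=-\sum_{T'}F_u(T'+q),\qquad
c=\sum_{T'}F(T'+p+q)>0,\qquad\varphi=I/c .
\]

Contract $P_1,\dots,P_{n-1}$. The result is a Lorentzian quadratic polynomial in the variables $R\cup\{p,q\}$. Let $\mathsf H$ be its Hessian. The vectors $v=(0;1,1)$ and $v'=(u;\varphi,-\varphi)$ satisfy
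\[
v^\top\mathsf Hv=2c>0,\qquad v'^\top\mathsf Hv=0,\qquad v'^\top\mathsf Hv'=-Q_n(u)+2\varphi^2c .
\]
Since $\mathsf H$ has only one positive eigenvalue,
\begin{equation}\label{cost}
2\varphi^2c\le Q_n(u).
\end{equation}

Apply the induction hypothesis twice. First take $\partial_pF$, with $R+q$ in place of $R$ and $u_q=-\varphi$. Then take $\partial_qF$, with $R+p$ in place of $R$ and $u_p=\varphi$. The required sums vanish because $I=\varphi c$.

For $k<n$, the two new values of $Q_k$ add up to $Q_k(u)$. Indeed, the only additional terms are
\[
\pm2\varphi\sum_{r\in R}u_r\sum_{T''}F(T''+p+q+r),
\]
with $T''$ a transversal of the pairs other than $P_k$ and $P_n$, and they cancel.

The left hand side of \eqref{tr} exceeds the sum of the two new left hand sides by
\[
2\varphi\sum_{T'}F(T'+p+q)\big(g(T'+p)-g(T'+q)\big).
\]
This is at most
\[
2\varphi^2c+\frac12\sum_{T'}F(T'+p+q)\big(g(T'+p)-g(T'+q)\big)^2 .
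\]
By \eqref{cost}, it is bounded by the terms on the right hand side of \eqref{tr} that have not yet been used.
\end{proof}

From now on, $F$ is multi-affine and Lorentzian of degree $d$, and its variables form $d$ pairs $P_1,\dots,P_d$. Let $\cT$ be the set of their transversals, and $\cT_i$ the set of transversals of the pairs other than $P_i$. In this appendix, $\cZ=\sum_{\mathsf B\in\cT}F(\mathsf B)$. For $k\ne i$, $\cZ_{ki}$ is the total weight of the sets that miss $P_k$, contain $P_i$, and meet every other pair once.

\begin{lemma}\label{pivot}
If $F$ is positive, there is an $i$ such that $\cZ_{ki}\le\cZ$ for all $k\ne i$.
\end{lemma}

\begin{proof}
Contract all pairs except $P_k$ and $P_i$, and set the two variables of each remaining pair equal. This gives the Lorentzian polynomial $\cZ_{ik}s_k^2+\cZ s_ks_i+\cZ_{ki}s_i^2$. Therefore $4\cZ_{ik}\cZ_{ki}\le\cZ^2$.

Do the same with three pairs $P_k,P_i,P_j$, and differentiate with respect to $s_j$. The Hessian of the result is
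\[
\begin{pmatrix}2\cZ_{ik}&\cZ&2\cZ_{ij}\\ \cZ&2\cZ_{ki}&2\cZ_{kj}\\2\cZ_{ij}&2\cZ_{kj}&0\end{pmatrix}.
\]
It has exactly one positive eigenvalue, so its determinant
\[
8\big(\cZ\cZ_{ij}\cZ_{kj}-\cZ_{ik}\cZ_{kj}^2-\cZ_{ki}\cZ_{ij}^2\big)
\]
is nonnegative. Hence $\cZ_{ki}\cZ_{ij}\le\cZ\cZ_{kj}$.

By these two inequalities, the relation $k\prec i$ defined by $\cZ_{ki}>\cZ$ is a strict partial order. Take a minimal element.
\end{proof}

\begin{lemma}\label{paired}
Let $\cZ>0$. For a function $g$ on sets of variables, let $\bar g=\cZ^{-1}\sum_{\mathsf B\in\cT}F(\mathsf B)g(\mathsf B)$ and
\[
D_i=\sum_{T\in\cT_i}\ \sum_{a\notin T}F(T+a)\big(g(T+a)-g(T)\big)^2 .
\]
Then
\[
\sum_{\mathsf B\in\cT}F(\mathsf B)\big(g(\mathsf B)-\bar g\big)^2\le(2d-1)\sum_{i=1}^dD_i .
\]
\end{lemma}

\begin{proof}
Substitute $\xi_a+\kappa\sum_b\xi_b$ for every variable $\xi_a$, and take the multi-affine part. By (L1) and (L4), this gives a positive Lorentzian polynomial for $\kappa>0$, and it converges to $F$ as $\kappa\to0$. So we may assume that $F$ is positive.

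Choose $i$ by Lemma \ref{pivot}, and let $P_i=\{a,b\}$. Let $\cZ_a$ and $\cZ_b$ be the weights of the transversals containing $a$ and $b$. Let $\Delta$ be the weighted mean of $g$ over the first class minus that over the second.

For $s\in\mathbb R$, apply Lemma \ref{transport} with $R=P_i$, $u_a=s/\cZ_a$ and $u_b=-s/\cZ_b$. Then $Q_k(u)=2s^2\cZ_{ki}/(\cZ_a\cZ_b)$, and
\[
2s\Delta=2\sum_{T\in\cT_i}F_u(T)g(T)+2\sum_{r\in P_i}u_r\sum_{T\in\cT_i}F(T+r)\big(g(T+r)-g(T)\big).
\]
Bound the first term by \eqref{tr}, and use
\[
\tfrac12\big(g(T)-g(\tilde T)\big)^2\le\big(g(T\cup\tilde T)-g(T)\big)^2+\big(g(T\cup\tilde T)-g(\tilde T)\big)^2 .
\]
In the second term use $2xy\le x^2+y^2$. Every summand of $D_i$ then occurs once, so
\[
2s\Delta\le s^2\,\frac{\cZ+2\sum_{k\ne i}\cZ_{ki}}{\cZ_a\cZ_b}+D_i\le s^2\,\frac{(2d-1)\cZ}{\cZ_a\cZ_b}+D_i .
\]
Optimizing over $s$ gives
\begin{equation}\label{between}
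\frac{\cZ_a\cZ_b}{\cZ}\,\Delta^2\le(2d-1)D_i .
\end{equation}

The sum to be estimated equals the left hand side of \eqref{between}, plus the corresponding sums within the two classes. For $d=1$ the latter vanish. For $d>1$ they are the same sums for $\partial_aF|_{\xi_b=0}$ and $\partial_bF|_{\xi_a=0}$, which are positive Lorentzian polynomials on $d-1$ pairs. For $j\ne i$, the quantities $D_j$ of these two polynomials are disjoint partial sums of the $D_j$ of $F$. By induction on $d$, the two classes together contribute at most $(2d-3)\sum_{j\ne i}D_j$.
\end{proof}

\end{document}
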